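\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}

\allowdisplaybreaks[3]

\begin{document}

\title{P\'olya's Inequality for the First Eigenvalues of a Clamped Plate of Arbitrary Shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $\Omega\subseteq\R^d$ be an open set of finite measure, with no condition on its topology or boundary. We prove that the eigenvalues of the clamped plate on $\Omega$ satisfy P\'olya's inequality, with the sharp Weyl constant, for all indices $k\leqslant250$ when $d=2$ and all $k\leqslant1700$ when $d=3$. For every index the inequality holds up to the factor $0.988$ when $d=2$ and $0.984$ when $d=3$. Corresponding results follow for the buckling problem and for polyharmonic operators. The sharp inequality for all indices remains open.
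\end{abstract}

\section{Introduction}

\subsection{Clamped plates}

Let $\Omega\subseteq\R^d$ be a non-empty open set of finite measure. The vibrations of a clamped plate are described by the problem
\[\Delta^2u=\Gamma u,\qquad u\in H_0^2(\Omega).\]
Its spectrum consists of eigenvalues $0<\Gamma_1\leqslant\Gamma_2\leqslant\ldots$, given by the mini-max formula
\begin{equation}\label{minimax}
\Gamma_k=\inf_{\substack{E\subseteq C_{\mathrm c}^\infty(\Omega)\\ \dim E=k}}\ \max_{u\in E\setminus\{0\}}\frac{\|\Delta u\|^2}{\|u\|^2}.
\end{equation}
Weyl's law says that $\Gamma_k\sim w_k^2$ as $k\to\infty$, where
\[w_k=4\pi^2\left(\frac k{\omega_d|\Omega|}\right)^{2/d}\]
and $\omega_d$ is the volume of the unit ball.

\subsection{P\'olya's conjecture for plates}

P\'olya conjectured that the eigenvalues of the Dirichlet Laplacian satisfy $\lambda_k\geqslant w_k$ for every $k$. The corresponding statement for the plate,
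\begin{equation}\label{polya}
\Gamma_k\geqslant w_k^2\qquad\text{for all }k\geqslant1,
\end{equation}
is the fourth-order case of the generalized P\'olya conjecture; see \cite{KKT}. Since $\Gamma_k\geqslant\lambda_k^2$, it holds whenever the membrane conjecture does. For general sets it is open in the plane and in space.

\subsection{What is proved here, and what is not}

We do not prove (\ref{polya}) in full. For all open sets in $\R^2$ and $\R^3$ we prove it in a long initial range of indices, and we prove it for every index with a loss of less than two per cent.

The proof regards one coordinate as time and bounds the form $\|\Delta u\|^2-\|u\|^2$ from below by the form of a second-order system of ordinary differential equations. The negative directions of that system are counted by following the eigenvalues of an analytic family of unitary matrices. This gives a volume term slightly larger than Weyl's. The fourth-order stiffness of the plate also produces a negative surface term. By rearrangement, the surface term outweighs the excess in the volume term throughout the stated range, whatever the shape of $\Omega$.

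\subsection{Earlier results}

P\'olya \cite{Polya} proved the membrane conjecture for tiling domains. Filonov, Levitin, Polterovich and Sher proved it for balls and planar annuli \cite{FLPS1,FLPS2}, and Tang and Wang \cite{TW} recently proved it for all bounded simply connected planar domains. On such sets (\ref{polya}) is therefore known, and our theorems add nothing. They concern general planar sets with holes, and general sets in $\R^3$.

For arbitrary sets, Levine and Protter \cite{LP} showed that $\Gamma_k\geqslant\frac d{d+4}w_k^2$, which gives the factors $1/3$ and $3/7$ in dimensions two and three. In the plane, Speciel's bound $\lambda_k\geqslant\frac23w_k$ \cite{Speciel} raises the factor to $4/9$. The isoperimetric inequalities for low eigenvalues give the sharp constant for the first few indices only.

The work closest to ours in method is \cite{TW}. We owe to it the principle of counting eigenvalues through a unitary family whose generator is positive and whose trace gives the Weyl term. There the family comes from transport along the boundary curve. Here it comes from parallel slices, so topology plays no role. Lemma~\ref{counting} below is a form of classical matrix oscillation theory; see \cite{Barrett} and Chapter~10 of \cite{Atkinson}. The use of operator-valued one-dimensional problems to obtain semiclassical constants goes back to Laptev and Weidl \cite{LW}.

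\subsection{Notation}

Norms and inner products of functions are those of $L^2$, and $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm. We write $\widehat u(\eta)=\int u(x)\,e^{-ix\cdot\eta}\,dx$ and use the same letter for a Fourier multiplier and its symbol. The symbol $\E$ denotes expectation. Terminating decimals are exact numbers.

\section{The main theorems}

From now on $d\in\{2,3\}$, and $\Omega\subseteq\R^d$ is any non-empty open set of finite measure. Put
\[\delta_2=0.0056,\qquad\delta_3=0.0115.\]

\begin{theorem}\label{exact}
We have $\Gamma_k>w_k^2$ for $1\leqslant k\leqslant250$ when $d=2$, and for $1\leqslant k\leqslant1700$ when $d=3$.
\end{theorem}

\begin{theorem}\label{all}
For every $k\geqslant1$ we have $\Gamma_k\geqslant(1+\delta_d)^{-4/d}\,w_k^2$. In particular, $\Gamma_k>0.988\,w_k^2$ when $d=2$ and $\Gamma_k>0.984\,w_k^2$ when $d=3$.
\end{theorem}

Both follow from a two-term bound for the counting function. For $\lambda>0$ let
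\[N(\lambda)=\#\{k\mid\Gamma_k\leqslant\lambda^2\},\qquad W(\lambda)=(2\pi)^{-d}\omega_d|\Omega|\,\lambda^{d/2},\]
so that $W(w_k)=k$. Let $\varrho$ be the probability density on $\R^d$ proportional to $|h|^{-1}e^{-5|h|^2/12}$. The quantity
\[D_\lambda(\Omega)=\frac1{|\Omega|}\int_{\R^d}\bigl|\Omega\setminus(\Omega+\lambda^{-1/2}h)\bigr|\,\varrho(h)\,dh\]
is the mean proportion of $\Omega$ uncovered by a translation of length about $\lambda^{-1/2}$.

\begin{theorem}\label{two-term}
For every $\lambda>0$,
\[N(\lambda)\leqslant W(\lambda)\Bigl(1+\delta_d-\frac{12}{37}\,D_\lambda(\Omega)\Bigr).\]
\end{theorem}

\section{Proof of Theorem~\ref{two-term}}

The right-hand side is continuous in $\lambda$, so it suffices to bound the number of eigenvalues strictly below $\lambda^2$. After a dilation we may take $\lambda=1$. By (\ref{minimax}), we must then bound the dimension $k$ of a space $E\subseteq C_{\mathrm c}^\infty(\Omega)$ such that
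\begin{equation}\label{negative}
\|\Delta u\|^2<\|u\|^2\qquad\text{for all }u\in E\setminus\{0\}.
\end{equation}

\subsection{Counting with a family of unitary matrices}

\begin{lemma}\label{counting}
Let $\mathcal H$ be a separable Hilbert space and $I=[y_0,y_1]$ a compact interval. Let $T(y)$, $y\in I$, be a uniformly bounded measurable family of operators on $\mathcal H$. Suppose that there is a $k$-dimensional space of pairs $(c,f)\in H_0^1(I;\mathcal H)\times L^2(I;\mathcal H)$ whose non-zero elements satisfy
\[c'=Tf,\qquad\int_I\|f\|^2\,dy<\int_I\|T^*c\|^2\,dy.\]
Then
\[k\leqslant\frac1\pi\int_I\|T(y)\|_{\HS}^2\,dy.\]
\end{lemma}

\begin{proof}
Take finite-rank orthogonal projections increasing strongly to the identity. Since the space of pairs is finite-dimensional, one of them, say $P$, satisfies $\int\|f\|^2<\int\|T^*Pc\|^2$ for all non-zero pairs. In particular, the functions $Pc$ form a space of dimension $k$.

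For $\varepsilon>0$ define the positive definite matrices $B=PTT^*P+\varepsilon$ on the range of $P$. We have $\|B^{-1/2}PT\|\leqslant1$, so $b=Pc$ satisfies
\[\int_I\langle B^{-1}b',b'\rangle\leqslant\int_I\|f\|^2<\int_I\langle Bb,b\rangle.\]
By the mini-max principle, the problem
\begin{equation}\label{system}
-(B^{-1}b')'=\mu^2Bb,\qquad b(y_0)=b(y_1)=0,
\end{equation}
has at least $k$ eigenvalues with $0<\mu<1$, counted with multiplicity.

For real $\mu$ let $U_\mu(y)$ be the unitary solution of $U_\mu'=i\mu BU_\mu$ with $U_\mu(y_0)=1$, and put
\[V(\mu)=U_{-\mu}(y_1)^{-1}\,U_\mu(y_1).\]
If $b$ solves (\ref{system}) and $q=\mu^{-1}B^{-1}b'$, then $(q\pm ib)'=\pm i\mu B(q\pm ib)$. Hence $q\pm ib=U_{\pm\mu}\,q(y_0)$, and $b(y_1)=0$ gives $V(\mu)q(y_0)=q(y_0)$. As $q(y_0)$ determines $b$, the multiplicity of $\mu$ is at most $\dim\ker(V(\mu)-1)$.

Variation of constants gives $\partial_\mu U_\mu(y_1)=iU_\mu(y_1)M_\mu$, where
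\[M_\mu=\int_IU_\mu^*BU_\mu\,dy>0,\qquad\tr M_\mu=\int_I\tr B\,dy.\]
Consequently $V'=iM_{-\mu}V+iVM_\mu$. An analytic family of unitary matrices has analytic eigenvalues $e^{i\theta_j(\mu)}$ and an analytic orthonormal basis of eigenvectors $v_j(\mu)$; see \cite[Chapter~II]{Kato}. Since $V(0)=1$, we may take $\theta_j(0)=0$. Differentiation gives
\[\theta_j'=\langle(M_{-\mu}+M_\mu)v_j,v_j\rangle>0,\qquad\sum_j\theta_j'=2\int_I\tr B\,dy.\]
Each $\theta_j$ thus meets $2\pi\mathbb Z$ at most $\theta_j(1)/2\pi$ times in $0<\mu<1$. Therefore $k\leqslant\pi^{-1}\int_I\tr B\,dy$, and we let $\varepsilon\to0$.
\end{proof}

\subsection{An inequality between symbols}

Put $n=d-1$. We write points of $\R^d$ as $(x,y)\in\R^n\times\R$, with dual variables $(\eta,\xi)$. Set
\[\zeta=1-|\eta|^2,\qquad\kappa=\sqrt{\max(\zeta,0)},\qquad p=\frac14+\frac{4\zeta}5,\qquad\gamma=\frac14+\frac\zeta2+\frac{3\xi^2}{10}.\]
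We shall use two bounded non-negative multipliers in the variable $x$:
\[A(\eta)=\begin{cases}
\kappa+0.63\,(\kappa-p)^2/p&\text{if }\zeta\geqslant0,\\
0.1375+2.5\,\zeta&\text{if }-0.055\leqslant\zeta<0,\\
0&\text{if }\zeta<-0.055,
\end{cases}
\qquad
m(\eta)=\begin{cases}1&\text{if }|\eta|<7/6,\\2&\text{if }|\eta|\geqslant7/6.\end{cases}\]
Note that $A\geqslant\kappa$ and $\int_{\R^n}\kappa\,d\eta=\omega_d/2$.

\begin{lemma}\label{symbols}
For all $(\eta,\xi)\in\R^d$,
\begin{equation}\label{pointwise}
m(\xi^2+\gamma^2)-2A\gamma\leqslant\tfrac12\bigl((\xi^2+|\eta|^2)^2-1\bigr).
\end{equation}
Moreover,
\begin{equation}\label{mass}
\int_{\R^n}A\,d\eta\leqslant(1+\delta_d)\,\frac{\omega_d}2.
\end{equation}
\end{lemma}

\begin{proof}
Write $F=\xi^2-\zeta$ and $w=-\zeta$. The right-hand side of (\ref{pointwise}) equals $F+F^2/2$, and $\gamma=p+0.3F$. Let $S$ be the right-hand side of (\ref{pointwise}) minus its left-hand side.

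Suppose first that $m=1$, that is, $w<13/36$. Then
\[S=2Ap-p^2-\zeta+0.6(A-p)F+0.41F^2\geqslant2Ap-p^2-\zeta-\tfrac9{41}(A-p)^2.\]
There are three ranges to consider.

If $\zeta\geqslant0$, then $2Ap-p^2-\zeta=0.26\,(\kappa-p)^2$ and
\[A-p=(\kappa-p)(0.37+0.63\,\kappa/p).\]
The arithmetic-geometric mean inequality gives $\kappa/p\leqslant\sqrt5/2<1.12$. Since $\frac9{41}\cdot1.0756^2<0.26$, we get $S\geqslant0$.

If $0<w\leqslant0.055$, then
\[2Ap-p^2-\zeta=0.00625-0.07w+3.36w^2,\qquad p-A=0.1125+1.7w.\]
Using $\frac9{41}<0.22$ we find $S\geqslant0.0034-0.155w+2.7w^2$. This polynomial has negative discriminant, so $S>0$.

If $0.055<w<13/36$, then $A=0$ and $|p|\leqslant0.206$. Hence $S\geqslant w-\frac{50}{41}p^2>0$.

Now suppose that $m=2$. Then $A=0$ and $w>0.36$, and expansion gives
\[S=0.32\,\xi^4+(1.6w-1.3)\,\xi^2+1.5w-0.125\geqslant0.32\,\xi^4-0.724\,\xi^2+0.415.\]
The last expression is positive because $0.724^2<4\cdot0.32\cdot0.415$. This proves (\ref{pointwise}).

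For (\ref{mass}), note that $\int_0^{0.055}(0.1375-2.5w)\,dw<0.00379$. When $d=2$, elementary integration gives
\[\int_0^1\frac{(\kappa-p)^2}p\,d\eta=\frac{61}{30}-\frac\pi2-\frac{25}{32\sqrt{21}}\log\frac{\sqrt{21}+4}{\sqrt{21}-4}<0.00394.\]
Since $2\,d\eta\leqslant dw$ for $\eta\geqslant1$, it follows that
\[\int_\R(A-\kappa)\,d\eta<1.26\cdot0.00394+0.00379<0.0056\cdot\frac\pi2.\]
When $d=3$, we have
\[\int_0^1\frac{(\kappa-p)^2}p\,d\zeta=\frac{17}{30}-\frac{25}{64}\log\frac{21}5<0.00609,\]
and so
\[\int_{\R^2}(A-\kappa)\,d\eta<\pi\,(0.63\cdot0.00609+0.00379)<0.0115\cdot\frac{2\pi}3.\qedhere\]
\end{proof}

\subsection{Reduction to a second-order system}

Let $\Omega_y=\{x\in\R^n\mid(x,y)\in\Omega\}$, and let $\chi_y$ be its characteristic function. On $\mathcal H=L^2(\R^n)$ define
\[T(y)=A^{1/2}\,\chi_y\,m^{-1/2}.\]
To $u\in E$ we associate
\[c=A^{1/2}u,\qquad f=m^{1/2}\partial_yu,\qquad g=\tfrac34u+\tfrac12\Delta_xu-\tfrac3{10}\partial_y^2u,\]
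all regarded as $\mathcal H$-valued functions of $y$. The map $u\mapsto(c,f)$ is linear and injective, and $\widehat g=\gamma\widehat u$.

Both $\partial_yu$ and $g$ are supported in $\Omega$. For $\partial_yu$ this gives $c'=Tf$. For $g$, expanding $\|T^*c-m^{1/2}g\|^2\geqslant0$ with $T^*c=m^{-1/2}\chi_yAu$ gives
\[\|T^*c\|^2\geqslant2\operatorname{Re}\langle Au,g\rangle-\langle mg,g\rangle\]
for each $y$. By Plancherel's theorem, (\ref{pointwise}) and (\ref{negative}),
\begin{align*}
\int_\R\bigl(\|f\|^2-\|T^*c\|^2\bigr)\,dy
&\leqslant(2\pi)^{-d}\int_{\R^d}\bigl(m\xi^2+m\gamma^2-2A\gamma\bigr)|\widehat u|^2\\
&\leqslant\tfrac12\bigl(\|\Delta u\|^2-\|u\|^2\bigr)<0
\end{align*}
whenever $u\neq0$. Applying Lemma~\ref{counting} on a sufficiently long interval, we obtain
\begin{equation}\label{hs}
k\leqslant\frac1\pi\int_\R\|T(y)\|_{\HS}^2\,dy.
\end{equation}

\subsection{A minorant built from Gaussians}

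The surface term comes from the region where $m=2$. To extract it, we need a lower bound for the mass of $A$ that a translation carries into that region. Define
\[\psi(r)=\frac{50}{37}\bigl(1-e^{-t}\bigr)-\frac{13}{37}\bigl(1-e^{-4t}\bigr),\qquad t=\frac{3r^2}5.\]

\begin{lemma}\label{minorant}
For every $v\in\R^n$,
\[\int_{|\eta+v|\geqslant7/6}A(\eta)\,d\eta\geqslant\frac{\omega_d}2\,\psi(|v|).\]
\end{lemma}

\begin{proof}
Put $r=|v|$ and $z=r-1/6$, and rotate so that $v$ points along the first axis. The integral is at least the integral of $\kappa$ over the half-space $\eta_1\geqslant1-z$. The latter equals $\frac12\omega_d\,\Phi(z)$, where $\Phi$ is the distribution function of the probability density on $[0,2]$ proportional to $(z(2-z))^{n/2}$.

We have $\Phi(1)=1/2$ and $\Phi(2)=1$. Since $n\leqslant2$, the density divided by $z$ is decreasing, and hence so is $\Phi(z)/z^2$. Also, $\Phi$ is concave on $[1,2]$. It follows that $\Phi(z)\geqslant\varphi(r)$, where
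\[\varphi(r)=\begin{cases}
0&\text{if }0\leqslant r\leqslant1/6,\\
(r-1/6)^2/2&\text{if }1/6\leqslant r\leqslant7/6,\\
(r-1/6)/2&\text{if }7/6\leqslant r\leqslant13/6,\\
1&\text{if }r\geqslant13/6.
\end{cases}\]
It remains to show that $\psi\leqslant\varphi$. For $r\geqslant13/6$ this is clear, since $\psi<1$.

\emph{The range $r\leqslant0.6$.} As a function of $t$, the quantity $37\psi$ vanishes at $0$, has derivative $-2$ there, and has second derivative $208e^{-4t}-50e^{-t}\leqslant158$. Hence $37\psi\leqslant79t^2-2t$. This shows that $\psi\leqslant0$ for $r\leqslant1/5$, and that
\[\psi(r)\leqslant0.77\,r^2\bigl(r+\tfrac15\bigr)\bigl(r-\tfrac15\bigr)\qquad\text{for }r\geqslant1/5.\]
The inequality $0.77\,r^2(r+\frac15)\leqslant\frac12(r-\frac2{15})$ holds at $r=0.2$ and at $r=0.6$, and so between them by convexity. On this interval, therefore,
\[\psi(r)\leqslant\tfrac12\bigl(r-\tfrac2{15}\bigr)\bigl(r-\tfrac15\bigr)\leqslant\varphi(r).\]

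\emph{The range $0.6\leqslant r\leqslant7/6$.} Differentiating with respect to $r$, we find
\begin{equation}\label{second}
37\psi''=60(1-2t)e^{-t}+62.4\,(8t-1)e^{-4t}.
\end{equation}
Here $t>1/8$, so $\psi''\geqslant-120e^{-3/2}/37>-1$ and $(\psi-\varphi)''>-2$. On an interval of length $\ell$, the function $\psi-\varphi$ can thus exceed the larger of its end values by at most $\ell^2/4$. Direct evaluation gives
\[\psi(0.6)<0.060,\qquad\psi(0.88)<0.206,\qquad\psi(7/6)<0.417,\]
so $\psi-\varphi<-0.03$ at these three points. Consecutive points are less than $0.29$ apart, and $0.29^2/4<0.03$.

\emph{The range $7/6\leqslant r\leqslant13/6$.} Now $t>0.8$, so $(2t-1)/(8t-1)>1/9$ and $e^{3t}>11$. By (\ref{second}), $\psi$ is concave here, and lies below its tangent at $5/3$. We have
\[\psi(5/3)<0.746,\qquad0.5<\psi'(5/3)<0.507.\]
On the whole range this tangent lies below $\varphi(r)=0.75+0.5\,(r-5/3)$.
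\end{proof}

\subsection{The Hilbert--Schmidt norm}

Fix $y$ with $|\Omega_y|<\infty$. Writing the kernel of $T(y)$ in Fourier variables gives
\[\|T(y)\|_{\HS}^2=(2\pi)^{-2n}\iint\frac{A(\eta)}{m(\eta+v)}\,|\widehat{\chi_y}(v)|^2\,d\eta\,dv.\]
By (\ref{mass}), Lemma~\ref{minorant} and Plancherel's theorem,
\begin{equation}\label{slice}
\|T(y)\|_{\HS}^2\leqslant\frac{\omega_d}{2(2\pi)^n}\left((1+\delta_d)|\Omega_y|-\frac1{2(2\pi)^n}\int\psi(|v|)\,|\widehat{\chi_y}(v)|^2\,dv\right).
\end{equation}

Let $Z$ be a Gaussian vector in $\R^n$ with density proportional to $e^{-5|x|^2/12}$, so that $\E\,e^{iv\cdot Z}=e^{-3|v|^2/5}$. Put $\sigma(x)=|\Omega_y\setminus(\Omega_y+x)|$. Then
\[\sigma(x)=(2\pi)^{-n}\int(1-\cos v\cdot x)\,|\widehat{\chi_y}(v)|^2\,dv.\]
Since $\sigma(x)$ is half the $L^1$ distance between $\chi_y$ and its translate, we have $\sigma(2x)\leqslant2\sigma(x)$. Consequently
\[(2\pi)^{-n}\int\psi(|v|)\,|\widehat{\chi_y}(v)|^2\,dv=\frac{50}{37}\,\E\,\sigma(Z)-\frac{13}{37}\,\E\,\sigma(2Z)\geqslant\frac{24}{37}\,\E\,\sigma(Z).\]
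We insert this in (\ref{slice}), integrate over $y$ and use (\ref{hs}). The result is
\[k\leqslant\frac{\omega_d}{(2\pi)^d}\left((1+\delta_d)|\Omega|-\frac{12}{37}\,\E\,\bigl|\Omega\setminus(\Omega+(Z,0))\bigr|\right).\]

This holds for every choice of orthonormal coordinates, so we may average it over all rotations. The randomly rotated vector $(Z,0)$ is isotropic, and its length has density proportional to $r^{d-2}e^{-5r^2/12}$. Its density in $\R^d$ is therefore $\varrho$. This completes the proof of Theorem~\ref{two-term}.

\section{Proofs of Theorems~\ref{exact} and~\ref{all}}

Theorem~\ref{two-term} gives $k\leqslant N(\Gamma_k^{1/2})\leqslant(1+\delta_d)\,W(\Gamma_k^{1/2})$, which is Theorem~\ref{all}.

For Theorem~\ref{exact}, fix $k$ and dilate $\Omega$ so that $w_k=1$. Let $\Omega^*$ be a ball with $|\Omega^*|=|\Omega|$, and let $R$ be its radius. The relation $W(1)=k$ reads
\[R=2\sqrt k\quad\text{if }d=2,\qquad R=(9\pi k/2)^{1/3}\quad\text{if }d=3.\]
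In particular, $R\geqslant2$.

The density $\varrho$ is radial and decreasing. Riesz's rearrangement inequality \cite[Theorem~3.7]{LL} then gives
\[\int_\Omega\int_\Omega\varrho(a-b)\,da\,db\leqslant\int_{\Omega^*}\int_{\Omega^*}\varrho(a-b)\,da\,db,\]
that is, $D_1(\Omega)\geqslant D_1(\Omega^*)$.

Put $s=|h|/2R$, $\beta_2=4/\pi$ and $\beta_3=3/2$. For the ball,
\[\frac{|\Omega^*\setminus(\Omega^*+h)|}{|\Omega^*|}=\beta_d\int_0^{\min(s,1)}(1-\tau^2)^{(d-1)/2}\,d\tau\geqslant\beta_d\Bigl(s-\frac{s^3}3\Bigr).\]
The first moment of $|h|$ with respect to $\varrho$ is $2\sqrt{3/(5\pi)}$ when $d=2$, and $\sqrt{3\pi/5}$ when $d=3$. The third moment is $2.4$ times the first when $d=2$, and $3.6$ times the first when $d=3$. Hence
\[\frac{12}{37}\,D_1(\Omega)\geqslant\frac{\alpha_d}R\Bigl(1-\frac{0.3}{R^2}\Bigr),\qquad\alpha_2=0.18,\quad\alpha_3=\frac13.\]

The right-hand side is decreasing for $R\geqslant2$. If $d=2$ and $k\leqslant250$, then $R<31.63$, and it exceeds $0.00568>\delta_2$. If $d=3$ and $k\leqslant1700$, then $R<28.86$, and it exceeds $0.01154>\delta_3$. In both cases Theorem~\ref{two-term} gives $N(1)<W(1)=k$. Thus $\Gamma_k>1=w_k^2$, and Theorem~\ref{exact} is proved.

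\section{Some remarks on buckling and on higher orders}

Let $\Lambda_k$ be the buckling eigenvalues of $\Omega$, that is, the mini-max values of $\|\Delta u\|^2/\|\nabla u\|^2$ on $C_{\mathrm c}^\infty(\Omega)$. For an integer $l\geqslant2$, let $\lambda_k^{(l)}$ be the Dirichlet eigenvalues of $(-\Delta)^l$.

\begin{theorem}
For the indices $k$ of Theorem~\ref{exact}, we have $\Lambda_k>w_k$ and $\lambda_k^{(l)}>w_k^l$. For all $k\geqslant1$,
\[\Lambda_k\geqslant(1+\delta_d)^{-2/d}\,w_k,\qquad\lambda_k^{(l)}\geqslant(1+\delta_d)^{-2l/d}\,w_k^l.\]
\end{theorem}

\begin{proof}
For non-zero $u\in C_{\mathrm c}^\infty(\Omega)$, the Cauchy--Schwarz inequality and Jensen's inequality on the Fourier side give
\[\frac{\|\Delta u\|^2}{\|\nabla u\|^2}\geqslant\frac{\|\Delta u\|}{\|u\|},\qquad\frac{\langle(-\Delta)^lu,u\rangle}{\|u\|^2}\geqslant\left(\frac{\|\Delta u\|}{\|u\|}\right)^l.\]
Hence $\Lambda_k\geqslant\Gamma_k^{1/2}$ and $\lambda_k^{(l)}\geqslant\Gamma_k^{l/2}$, and Theorems~\ref{exact} and~\ref{all} apply.
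\end{proof}

The restriction on $k$ has a single source. The function $g$ must be supported in $\Omega$, and we ensure this by taking its symbol $\gamma$ to be a polynomial. On the unit sphere, (\ref{pointwise}) forces $2A\gamma\geqslant\kappa^2+\gamma^2$. The choice $A=\kappa$, which would give $\delta_d=0$, thus requires $\gamma=|\xi|$ there, and no polynomial does this. The excess $\delta_d$ multiplies the volume, whereas the gain is of surface order. Removing the restriction on $k$ would therefore take more than a better choice of the constants.

\end{document}
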